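\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Ha}{\mathbf H}
\newcommand{\LL}{\mathcal L}
\newcommand{\cone}{\mathcal C}
\newcommand{\scal}[1]{\langle#1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PW}{PW}
\DeclareMathOperator{\BMO}{BMO}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thmA}{Theorem \ref{thm:convex}}
\newtheorem*{thmB}{Theorem \ref{thm:polytope}}
\newtheorem*{thmC}{Theorem \ref{thm:polydisc}}
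\newtheorem*{thmD}{Theorem \ref{thm:toeplitz}}

\begin{document}

\title[The failure of Nehari's theorem in several variables]{The sharp failure of Nehari's theorem on the polydisc and on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Nehari's theorem is false on the bidisc, and we determine the open convex sets $\Xi\subset\R^d$ for which every bounded Hankel operator
$$\Gamma_f(g)(x)=\int_\Xi f(x+y)g(y)\,dy,\quad x\in\Xi,$$
has a bounded symbol. They are the slabs, the half-spaces, and $\R^d$ itself. For every convex polytope, simple or not, we find the optimal substitute: $f$ agrees with the Fourier transform of a bounded function at distance more than $\delta$ from the boundary of $2\Xi$, at a cost of order $(\log\log(1/\delta))^{\lfloor d/2\rfloor/2}$. Likewise, the best constant for extending an $N\times N$ $d$-multilevel block Toeplitz matrix to an infinite one is of exact order $(\log\log N)^{\lfloor d/2\rfloor/2}$.
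\end{abstract}
\maketitle

\section{Introduction}

Let $\Xi\subset\R^d$ be a non-empty open convex set and put $\Omega=\Xi+\Xi=2\Xi$. A distribution $f\in\mathcal D'(\Omega)$ generates the general domain Hankel operator $\Gamma_f=\Gamma_{f,\Xi}$ on $L^2(\Xi)$,
$$\Gamma_f(g)(x)=\int_\Xi f(x+y)g(y)\,dy,\quad x\in\Xi,\ g\in C_c^\infty(\Xi).$$
Write $\hat g(\xi)=\int g(x)e^{-2\pi ix\cdot\xi}\,dx$. If $f=\hat b|_\Omega$ with $b\in L^\infty(\R^d)$, then $\|\Gamma_f\|\leq\|b\|_\infty$, and $b$ is called a bounded symbol of $\Gamma_f$. We say that \emph{Nehari's theorem holds for $\Xi$} if every bounded $\Gamma_f$ has a bounded symbol. In one variable this is always so.

\begin{theorem*}[Nehari \cite{Neh}, Rochberg \cite{Roc}]
Let $I\subset\R$ be an open interval, bounded or not. Every bounded operator $\Gamma_{f,I}$ has a symbol $b$ with $\|b\|_\infty\leq C\|\Gamma_{f,I}\|$, where $C$ is an absolute constant.
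\end{theorem*}

The main theorem of Carlsson and Perfekt \cite{CP} asserts that Nehari's theorem holds for every simple convex polytope. Their proof is a reduction to the orthant $\R_+^d$, $\R_+=(0,\infty)$, that is, to small Hankel operators on the polydisc. For this case they quote Ferguson--Lacey \cite{FL} and Lacey--Terwilleger \cite{LT}. A gap was later found in the proof of the quoted result, see \cite{HTV}, and the problem has since been open for the orthant and for every polytope of dimension $d\geq2$; see \cite{Bam3,BP}.

Our first purpose is to settle the problem for all convex domains. It turns out that the one-variable theorem accounts for every positive case.

\begin{thmA}
Nehari's theorem holds for an open convex set $\Xi\subset\R^d$ if and only if $\Xi$ is $\R^d$, a half-space, or a slab between two parallel hyperplanes.
\end{thmA}

Thus the statements of \cite{FL,LT}, and with them that of \cite[Theorem 5.3]{CP}, are false for $d\geq2$. Our second purpose is to replace them with optimal true statements. These are governed by the function
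$$\LL_d(t)=(\log\log t)^{\frac12\lfloor d/2\rfloor},\quad t\geq16.$$
Let $\Omega_\delta=\{\xi\in\Omega:\dist(\xi,\partial\Omega)>\delta\}$. In the next theorem the polytope need not be simple.

\begin{thmB}
Let $\Xi\subset\R^d$ be an open convex polytope. There are constants $c,C,\delta_0>0$, depending on $\Xi$, such that the following holds for $0<\delta<\delta_0$. If $\Gamma_f$ is bounded, then there is $b\in L^\infty(\R^d)$ with $\hat b=f$ on $\Omega_\delta$ and
$$\|b\|_\infty\leq C\LL_d(1/\delta)\|\Gamma_f\|.$$
Conversely, there is an $f$ with $\|\Gamma_f\|=1$ such that $\|b\|_\infty\geq c\LL_d(1/\delta)$ whenever $\hat b=f$ on $\Omega_\delta$.
\end{thmB}

Both theorems come from a result on the polydisc. Let $\N=\{0,1,\ldots\}$. For an analytic polynomial $P(z)=\sum_{n\in\N^d}\hat P(n)z^n$, let $\Ha_P=\{\hat P(m+n)\}_{m,n\in\N^d}$ be its Hankel matrix, acting on $\ell^2(\N^d)$, and let
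$$\|P\|_*=\inf\{\|b\|_{L^\infty(\T^d)}:\hat b(n)=\hat P(n)\text{ for all }n\in\N^d\}.$$

\begin{thmC}
There are constants $c,C>0$, depending only on $d$, such that
$$c\LL_d(N)\leq\sup_P\frac{\|P\|_*}{\|\Ha_P\|}\leq C\LL_d(N),\quad N\geq16,$$
where $P\neq0$ runs over the analytic polynomials of degree at most $N$ in each variable.
\end{thmC}

Finally, we apply this to matrix extension. A $d$-multilevel block Toeplitz matrix is a matrix $\{a_{j-k}\}$ whose indices $j,k$ run over $\{0,\ldots,N\}^d$ or, in the infinite case, over $\N^d$. Let $C_d(N)$ be the least constant such that each finite matrix $T$ of this kind has an infinite extension of norm at most $C_d(N)\|T\|$. It is known that $C_1(N)\leq3$, see \cite{BT,NF}, and \cite[Theorem 7.1]{CP} states that $C_d(N)$ is bounded in $N$ for every $d$. The correct order is as follows.

\begin{thmD}
There are constants $c,C>0$, depending only on $d$, such that $c\LL_d(N)\leq C_d(N)\leq C\LL_d(N)$ for $N\geq16$.
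\end{thmD}

Section~\ref{sec:background} fixes notation and discusses earlier work. Section~\ref{sec:example} contains the counterexample on the bidisc. It is elementary and can be read on its own. The matching upper bound is proved in Section~\ref{sec:upper}. Section~\ref{sec:convex} collects the convex geometry that we need, and in Section~\ref{sec:hankel} we prove Theorems~\ref{thm:convex} and~\ref{thm:polytope}. Theorem~\ref{thm:toeplitz} is deduced in Section~\ref{sec:toeplitz}.

\section{Further background and related results}\label{sec:background}

\subsection{Hankel operators on the polydisc}
Integrals over $\T^d$ are taken with respect to normalized Lebesgue measure. The spectrum of a function is the support of its Fourier coefficients, and $H^2(\T^d)$ consists of the $L^2$ functions with spectrum in $\N^d$. The norm $\|\Ha_P\|$ is the supremum of $|\scal{P,FG}|$ over unit vectors $F,G\in H^2(\T^d)$. By the Hahn--Banach theorem, $\|P\|_*$ is the supremum of $|\scal{F,P}|/\|F\|_1$ over analytic polynomials $F\neq0$. In particular,
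\begin{equation}\label{eq:test}
\|P\|_*\geq\|P\|_2^2/\|P\|_1.
\end{equation}
Following a suggestion of Helson, Ortega-Cerd\`a and Seip \cite{OS} used this test to show that the Nehari constant of $\T^d$, if finite, grows at least exponentially with $d$.

Theorem~\ref{thm:polydisc} and the closed graph theorem, applied on the norm closure of the matrices $\Ha_P$, show that for $d\geq2$ there is even a compact Hankel matrix without a bounded symbol. By the equivalences explained in \cite{FL,LT}, it also follows that $H^1(\T^d)$ is not the weak product $H^2(\T^d)\odot H^2(\T^d)$, and that the norm of an iterated commutator with Hilbert transforms does not control the product $\BMO$ norm of its symbol.

\subsection{Hankel operators on convex domains}
We write $(f,\varphi)$ for the action of a distribution on a test function. For an open set $U\subset\Omega$, let
$$\|f\|_{*,U}=\sup\{|(f,\varphi)|:\varphi\in C_c^\infty(U),\ \|\hat\varphi\|_1\leq1\}.$$
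By the Hahn--Banach theorem, this is the least norm of a function $b\in L^\infty(\R^d)$ with $\hat b=f$ on $U$. Suppose that $\Xi$ is transformed by an invertible map $x\mapsto Ax+x_0$, and that $f$ and $U$ are pushed forward by $\xi\mapsto A\xi+2x_0$. Then $\|\Gamma_f\|$ and $\|f\|_{*,U}$ are unchanged. We will therefore choose affine coordinates freely.

We use two results from \cite{CP}, neither of which depends on \cite{FL,LT}. First, the bounded operators $\Gamma_{f,\Xi}$ form a Banach space, namely the dual of the weak product $\PW_\Xi\odot\PW_\Xi$ of Paley--Wiener spaces \cite[Proposition 5.1]{CP}. By the open mapping theorem, Nehari's theorem for $\Xi$ thus implies an estimate
\begin{equation}\label{eq:nehari}
\|f\|_{*,\Omega}\leq C\|\Gamma_f\|,\quad f\in\mathcal D'(\Omega).
\end{equation}
Second, let $\Xi_n$ be open convex sets increasing to $\Xi$, with $\dist(\Xi_n,\partial\Xi)>1/n$. Then there are $f_n\in C_c^\infty(\R^d)$ such that
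\begin{equation}\label{eq:approx}
f_n\to f\text{ in }\mathcal D'(\Omega),\qquad\|\Gamma_{f_n,\Xi_n}\|\leq\|\Gamma_{f,\Xi}\|,
\end{equation}
see \cite[Proposition 3.2]{CP}.

\subsection{Brief historical overview}
Rochberg \cite{Roc} asked about Hankel operators for the disc in $\R^2$. Brevig and Perfekt \cite{BrP} showed that Nehari's theorem fails there, and Bampouras \cite{Bam1} extended this to convex sets with infinitely many extreme points. The smooth case of Theorem~\ref{thm:convex} is proved by their method. That method does not reach polytopes or the orthant.

The known positive results in several variables need additional hypotheses. Helson \cite{Hel} proved that Hilbert--Schmidt Hankel operators on the polydisc have bounded symbols, and Bampouras \cite{Bam3} did the same for convex sets containing no line. Bampouras and Perfekt \cite{BP} obtained bounded symbols for all Schatten classes $S^p$, $p<\infty$, on the quadrant and on polygons; see also \cite{LW}. Our counterexample shows that their theorem does not extend to compact operators. Holmes, Treil and Volberg \cite{HTV} treated a dyadic model under a restriction on the Haar coefficients of the symbol.

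Our construction builds on Carleson's example \cite{Car}, which separates the rectangular Carleson condition from the product condition of Chang and Fefferman \cite{Cha,CF}. We use it in the recursive form presented by Tao \cite{Tao}. The new point is to place the oscillation of the example in the two mixed frequency quadrants, where analytic functions cannot detect it. We do not obtain an intrinsic description of the bounded Hankel operators on the bidisc.

\section{A counterexample on the bidisc}\label{sec:example}

\begin{theorem}\label{thm:example}
For every integer $M\geq4$ there is an analytic polynomial $P$ on $\T^2$, with spectrum in $[1,N_M]^2$, $N_M=(12M^4)^{2^{M+1}}$, such that
$$\|\Ha_P\|\leq18,\qquad\|P\|_2^2\geq1/2,\qquad\|P\|_1\leq4M^{-1/2}.$$
\end{theorem}

The polynomial has one term for each leaf of a binary tree of height $M$. The moduli of the terms imitate critical percolation on the tree, so $P$ essentially lives on a set of measure $O(1/M)$.

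\subsection{The construction}
Let $m=M^4$ and $K=12m$. Let $\chi$ be the indicator function of a half circle and let $h$ be its Fej\'er mean, $\hat h(j)=(1-\frac{|j|}{m+1})_+\hat\chi(j)$. Then $h$ has degree at most $m$, $0\leq h\leq1$, and $\int h=1/2$. Put $\rho=\int h^2\leq1/2$. Since $|\hat\chi(j)|\leq1/(\pi|j|)$ and $1-(1-t)_+^2\leq\sqrt{2t}$, Parseval's identity gives
$$\int h(1-h)=\int\chi^2-\int h^2\leq\sum_{j\neq0}\frac{\sqrt{2|j|/m}}{\pi^2j^2}\leq M^{-2}.$$
As $h-h^k\leq(k-1)h(1-h)$, Bernoulli's inequality yields
\begin{equation}\label{eq:moments}
1-\frac{2(k-1)}M\leq\Big(2\int h^k\Big)^M\leq1,\quad k=2,3,4.
\end{equation}

Consider the words of length at most $M$ in the letters $0$ and $1$. We write $|v|$ for the length of $v$, $u\preceq v$ if $u$ is an initial segment of $v$, and $v^-$ for $v$ with its last letter removed. Let $V$ be the set of non-empty words. The letter $\ell$ always denotes a leaf, that is, a word of length $M$.

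Enumerate $V$ lexicographically in two ways, $\alpha,\beta\colon V\to\{1,\ldots,2^{M+1}-2\}$. For $\alpha$ the letter $0$ comes before $1$, and for $\beta$ the letter $1$ comes before $0$. In both cases a word precedes its extensions. Let $r(v)$ be the number of words $u\succeq v$. In either enumeration these words occupy $r(v)$ consecutive places, starting with that of $v$. For $v\in V$, put
$$x_v=\tfrac12K^{\alpha(v)},\quad x_v'=K^{r(v)}x_v,\qquad y_v=\tfrac12K^{\beta(v)},\quad y_v'=K^{r(v)}y_v.$$
Let $X_v=[x_v,x_v')$, $Y_v=[y_v,y_v')$, and $X_\emptyset=Y_\emptyset=[0,\infty)$. If $u\preceq v$, then $X_v\subset X_u$ and $Y_v\subset Y_u$. If $u$ and $v$ are incomparable, then, possibly after interchanging them,
\begin{equation}\label{eq:opposite}
x_u'\leq x_v\quad\text{and}\quad y_v'\leq y_u.
\end{equation}

For $(z,w)\in\T^2$ define
$$\zeta_v=z^{K^{\alpha(v)}}\,\overline w^{\,K^{\beta(v)}},\qquad h_v=\prod_{\emptyset\neq u\preceq v}h(\zeta_u),\qquad W_v=h_v^2,$$
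with $W_\emptyset=1$. The conjugation of $w$ is essential. Our polynomial is
$$P=\sum_\ell P_\ell,\qquad P_\ell=z^{6mx_\ell}w^{6my_\ell}h_\ell.$$
The degree of $h_\ell$ is at most $4mx_\ell$ in $z$ and at most $4my_\ell$ in $w$. Since $x_\ell'=12mx_\ell$ and $y_\ell'=12my_\ell$,
\begin{equation}\label{eq:spec}
\text{the spectrum of $P_\ell$ lies in }[2x_\ell,x_\ell')\times[2y_\ell,y_\ell').
\end{equation}
In particular, the spectrum of $P$ lies in $[1,N_M]^2$.

Note that $4m\sum_{1\leq i<a}K^i<K^a$ for all $a$. Hence a trigonometric polynomial in the variables $\zeta_v$, of degree at most $4m$ in each, has integral over $\T^2$ equal to its constant term. When integrating such polynomials we may therefore treat the $\zeta_v$ as independent and uniformly distributed.

\begin{lemma}\label{lem:small}
We have $1/2\leq\|P\|_2^2\leq1$ and $\|P\|_1\leq4M^{-1/2}$.
\end{lemma}

\begin{proof}
The $P_\ell$ have disjoint spectra, so $\|P\|_2^2=\sum_\ell\int W_\ell=(2\rho)^M$. The first claim follows from \eqref{eq:moments}. Define $S_\ell=1$ for the leaves and, recursively,
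$$S_v=1-\big(1-h(\zeta_{v0})^2S_{v0}\big)\big(1-h(\zeta_{v1})^2S_{v1}\big),\quad|v|<M.$$
Put $S=S_\emptyset$. Then $W_\ell\leq S\leq1$ for every $\ell$. By independence, $\int S_v=s_{M-|v|}$, where $s_0=1$ and
$$s_{k+1}=1-(1-\rho s_k)^2\leq s_k-s_k^2/4.$$
Thus $1/s_{k+1}\geq1/s_k+1/4$, and
\begin{equation}\label{eq:survival}
\|S\|_2^2\leq\int S\leq4/M.
\end{equation}
Using \eqref{eq:moments} with $k=3$, we conclude that
\begin{equation*}
\|P\|_1\leq\int|P|S+\sum_\ell\int h_\ell(1-h_\ell^2)\leq\frac2{\sqrt M}+1-\Big(2\int h^3\Big)^M\leq\frac2{\sqrt M}+\frac4M\leq\frac4{\sqrt M}.\qedhere
\end{equation*}
\end{proof}

\subsection{An embedding inequality for analytic functions}
Let $E_\ell$ be the Fourier projection onto the frequencies $n$ with $|n_1|<x_\ell'$ and $|n_2|<y_\ell'$. The next lemma is the heart of the matter. As we shall see, it is false without analyticity.

\begin{lemma}\label{lem:embed}
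For every $g\in H^2(\T^2)$,
$$\sum_\ell\int W_\ell|E_\ell g|^2\leq70\|g\|_2^2.$$
\end{lemma}

\begin{proof}
For $v\in V$ let
$$D_v=W_v-\rho W_{v^-}=W_{v^-}\big(h(\zeta_v)^2-\rho\big).$$
This function is real, and $D_v\leq W_{v^-}$. The degree of $W_{v^-}$ in $z$ is at most $2m\sum_{1\leq i<\alpha(v)}K^i\leq x_v$, and its degree in $w$ is at most $y_v$. The factor $h(\zeta_v)^2-\rho$ has only frequencies $(2jx_v,-2jy_v)$ with integers $j\neq0$. Hence every frequency $n$ of $D_v$ satisfies
\begin{equation}\label{eq:mixed}
(n_1\geq x_v\text{ and }n_2\leq-y_v)\quad\text{or}\quad(n_1\leq-x_v\text{ and }n_2\geq y_v).
\end{equation}

For $v\preceq\ell$, write $E_\ell g=g_v+G_{v,\ell}$, where $g_v$ is the part of $g$ with spectrum in $[0,x_v)\times[0,y_v)$. By \eqref{eq:mixed}, every frequency of $D_vg_v$ has a negative coordinate, so $D_vg_v$ is orthogonal to $H^2(\T^2)$. Therefore
$$\int D_v|E_\ell g|^2=\int D_v|G_{v,\ell}|^2\leq\int W_{v^-}|G_{v,\ell}|^2.$$
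Telescoping gives $W_\ell=\rho^M+\sum_{\emptyset\neq v\preceq\ell}\rho^{M-|v|}D_v$. Since $\rho\leq1/2$, we obtain
\begin{equation}\label{eq:reduce}
\sum_\ell\int W_\ell|E_\ell g|^2\leq\|g\|_2^2+[G]^2,\qquad[G]^2:=\sum_{v\in V}2^{|v|-M}\sum_{\ell\succeq v}\int W_{v^-}|G_{v,\ell}|^2.
\end{equation}
Here $[\,\cdot\,]$ is a seminorm on families of functions indexed by the pairs $(v,\ell)$. Note that the inner sum has $2^{M-|v|}$ terms.

Every frequency $n$ of $G_{v,\ell}$ lies in $[0,x_v')\times[0,y_v')$, and is of exactly one of the following types:
\begin{enumerate}
\item[(0)] $n_1\in X_v$ and $n_2\in Y_v$;
\item[(1)] $n_1<x_v$ and $n_2\in Y_v$;
\item[(2)] $n_1\in X_v$ and $n_2<y_v$.
\end{enumerate}
For type (1), let $t$ be the shortest non-empty word $t\preceq v$ with $n_1<x_t$, and classify $n$ according to $k=|v|-|t|\geq0$. Classify type (2) symmetrically. This gives a decomposition
$$G=G^0+\sum_{k\geq0}(G^{1,k}+G^{2,k}).$$

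Consider $G^0$ first. Given $n$, let $u$ be the longest word with $n\in X_u\times Y_u$. If $n$ occurs in $G^0_{v,\ell}$, then $v\preceq u$. Since $n_1<x_\ell'$ and $n_2<y_\ell'$, \eqref{eq:opposite} also forces $u\preceq\ell$. There are $2^{M-|u|}$ such leaves, and $\sum_{v\preceq u}2^{|v|-M}2^{M-|u|}\leq2$. As $W_{v^-}\leq1$, Parseval's identity shows that $[G^0]^2\leq2\|g\|_2^2$.

Next let $F=G^{1,k}_{v,\ell}$, and let $t\preceq v$ have length $|v|-k$. The frequencies of $|F|^2$ satisfy $|n_1|<x_t$. By \eqref{eq:mixed} we have $\int D_s|F|^2=0$ for all $s\succeq t$, that is, $\int W_s|F|^2=\rho\int W_{s^-}|F|^2$. Applying this to the $k$ words $s\neq v$ with $t\preceq s\preceq v$, we find that
$$\int W_{v^-}|F|^2=\rho^k\int W_{t^-}|F|^2\leq2^{-k}\|F\|_2^2.$$
Moreover, for fixed $k$, a frequency $n$ occurs in $G^{1,k}_{v,\ell}$ for at most one $v$. Indeed, the non-empty words $s$ with $n_2\in Y_s$ form a chain, $t$ is the shortest member of this chain with $n_1<x_t$, and $v$ is the member of length $|t|+k$. Hence $[G^{1,k}]^2\leq2^{-k}\|g\|_2^2$. The same bound holds for $G^{2,k}$.

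Altogether,
$$[G]\leq\Big(\sqrt2+2\sum_{k\geq0}2^{-k/2}\Big)\|g\|_2\leq8.25\,\|g\|_2,$$
and the lemma follows from \eqref{eq:reduce}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
It remains to estimate $\|\Ha_P\|$. Let $\Pi_\ell$ be the Fourier projection onto $X_\ell\times[0,y_\ell')$. These projections are mutually orthogonal. Suppose that two frequencies in $\N^2$ add up to a frequency of $P_\ell$. By \eqref{eq:spec}, both lie in $[0,x_\ell')\times[0,y_\ell')$, and at least one has its first coordinate in $X_\ell$. For $F,G\in H^2(\T^2)$ we therefore have
$$\scal{P_\ell,FG}=\scal{P_\ell,\ \Pi_\ell F\cdot E_\ell G+E_\ell F\cdot\Pi_\ell G-\Pi_\ell F\cdot\Pi_\ell G}.$$
Recall that $|P_\ell|^2=W_\ell\leq1$. Summing over $\ell$ and using the Cauchy--Schwarz inequality and Lemma~\ref{lem:embed}, we get
\begin{equation*}
|\scal{P,FG}|\leq(2\sqrt{70}+1)\|F\|_2\|G\|_2\leq18\|F\|_2\|G\|_2.\qedhere
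\end{equation*}
\end{proof}

\subsection{Two consequences}
Tensor products give the lower bound in every dimension.

\begin{corollary}\label{cor:tensor}
There is $c>0$, depending only on $d$, such that for every $N\geq16$ some analytic polynomial $P\neq0$ on $\T^d$ with spectrum in $[1,N]^d$ satisfies
$$\|P\|_2^2/\|P\|_1\geq c\LL_d(N)\|\Ha_P\|.$$
\end{corollary}

\begin{proof}
If $N<N_4$, take $P=z_1\cdots z_d$. Otherwise let $M$ be maximal with $N_M\leq N$, so that $\log\log N\leq CM$. Take the product of $\lfloor d/2\rfloor$ copies of the polynomial of Theorem~\ref{thm:example} in separate pairs of variables, and multiply by $z_d$ if $d$ is odd. All three norms are multiplicative under such products.
\end{proof}

The second consequence is not needed later. Chang \cite{Cha} characterized the measures on $\D^2$ that embed the Poisson integrals $\mathcal Pg$ of all $g\in L^2(\T^2)$. Her condition is not necessary for embedding the analytic ones.

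\begin{corollary}
There is a finite positive measure $\mu$ on $\D^2$ for which an estimate $\int|\mathcal Pg|^2\,d\mu\leq C\|g\|_2^2$ holds on $H^2(\T^2)$, but no such estimate holds on $L^2(\T^2)$.
\end{corollary}

\begin{proof}
Let $\widetilde E_\ell$ be the Fourier multiplier $\exp(-|n_1|/x_\ell'-|n_2|/y_\ell')$. Push the measure with density $W_\ell$ forward by $(z,w)\mapsto(e^{-1/x_\ell'}z,e^{-1/y_\ell'}w)$, and sum over $\ell$. The resulting measure $\mu_M$ satisfies
$$\int|\mathcal Pg|^2\,d\mu_M=\sum_\ell\int W_\ell|\widetilde E_\ell g|^2.$$
Since $|e^{-t}-\chi_{[0,1)}(t)|\leq\min(t,1/t)$, and the numbers $x_\ell'$ and $y_\ell'$ form lacunary sets, we have $\sum_\ell\|(\widetilde E_\ell-E_\ell)g\|_2^2\leq C\|g\|_2^2$ on $L^2(\T^2)$. By Lemma~\ref{lem:embed}, the estimate on $H^2(\T^2)$ holds for $\mu_M$, uniformly in $M$.

On the other hand, $E_\ell W_\ell=W_\ell$ and $S\geq W_\ell$. By \eqref{eq:moments},
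$$\sum_\ell\int W_\ell E_\ell S\geq\sum_\ell\int W_\ell^2\geq1-6/M.$$
As $\sum_\ell\int W_\ell\leq1$, it follows that $\sum_\ell\int W_\ell|E_\ell S|^2\geq1/4$ for $M\geq12$. In view of \eqref{eq:survival}, the constant for $\mu_M$ on $L^2(\T^2)$ is at least $cM$ for large $M$. Take $\mu=\sum_{j\geq2}j^{-2}\mu_{j^3}$.
\end{proof}

\section{The upper bound on the polydisc}\label{sec:upper}

In this section constants depend only on $d$, and $\nu=\lfloor d/2\rfloor$. A bounded Hankel operator satisfies a Carleson condition on rectangles. We first compute the cost of passing from this condition to the product condition when there are only finitely many scales.

\subsection{Rectangular Carleson conditions}
Let $\E^i_t$ denote averaging in the $i$th variable of $\T^d$ over dyadic arcs of measure $2^{-t}$. Fix $L\geq1$. The indices $j,k$ run over $\{0,\ldots,L\}^d$. For $\sigma\subset\{1,\ldots,d\}$, put $\E^\sigma_j=\prod_{i\in\sigma}\E^i_{j_i}$, and write $k\geq_\sigma j$ if $k_i\geq j_i$ for all $i\in\sigma$. We omit $\sigma$ when it is the full set. A family of functions $\omega_j\geq0$ is \emph{adapted} if $\E_j\omega_j=\omega_j$. It satisfies the \emph{box condition} if
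\begin{equation}\label{eq:box}
\E_j\sum_{k\geq j}\omega_k\leq1\quad\text{for all }j.
\end{equation}

\begin{lemma}\label{lem:box}
Let $(\omega_j)$ be adapted and satisfy \eqref{eq:box}. Then $Z=\sum_j\omega_j$ satisfies
$$\int Z^2\leq C(\log(L+8))^\nu\int Z.$$
\end{lemma}

\begin{proof}
Let $q=\log(L+8)\geq2$. We begin with an inequality of Garsia \cite{Gar}. Let $A_0,\ldots,A_L\geq0$ be bounded, with $\E^i_tA_t=A_t$. Put $Y=\sum_tA_t$, $Y_t=\E^i_t\sum_{s\geq t}A_s$, and $B_t=\sum_{s\leq t}A_s$, with $B_{-1}=0$. Then
$$Y^q\leq q\sum_tA_tB_t^{q-1}=q\sum_t(B_t^{q-1}-B_{t-1}^{q-1})\sum_{s\geq t}A_s.$$
Integration gives $\int Y^q\leq q\int Y^{q-1}\max_tY_t$. By H\"older's inequality,
\begin{equation}\label{eq:garsia}
\int Y^q\leq q^q\sum_t\int Y_t^q.
\end{equation}

Now let $Y^\sigma_j=\E^\sigma_j\sum_{k\geq_\sigma j}\omega_k$. We claim that
\begin{equation}\label{eq:Y}
\int(Y^\sigma_j)^q\leq\big(q^q(L+1)\big)^{d-|\sigma|}\int Z.
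\end{equation}
For the full set $\sigma$ this holds because $Y^\sigma_j\leq1$ and $\int Y^\sigma_j\leq\int Z$. If $i\notin\sigma$, apply \eqref{eq:garsia} to $A_t=\E^\sigma_j\sum_{k\geq_\sigma j,\,k_i=t}\omega_k$. Then $Y=Y^\sigma_j$, and each $Y_t$ is of the form $Y^{\sigma\cup\{i\}}_{j'}$. So \eqref{eq:Y} follows by downward induction on $|\sigma|$.

Let $Y^*$ be the maximum of the functions $Y^\sigma_j$ with $|\sigma|\geq d/2$. For these sets $d-|\sigma|\leq\nu$. Since $(L+1)^{1/q}\leq e$, summing \eqref{eq:Y} over $\sigma$ and $j$ gives
$$\|Y^*\|_q\leq Cq^\nu\Big(\int Z\Big)^{1/q}.$$
For any pair $j,k$ there is a set $\sigma$ with $|\sigma|\geq d/2$ such that $k\geq_\sigma j$ or $j\geq_\sigma k$. This observation is the source of the exponent $\nu$. It gives
$$\int Z^2\leq2\sum_{|\sigma|\geq d/2}\sum_j\int\omega_j\sum_{k\geq_\sigma j}\omega_k=2\sum_{|\sigma|\geq d/2}\sum_j\int\omega_jY^\sigma_j\leq2^{d+1}\|Z\|_{q'}\|Y^*\|_q.$$
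By H\"older's inequality, $\|Z\|_{q'}\leq(\int Z)^{1-2/q}(\int Z^2)^{1/q}$. If $Z\neq0$, the ratio $B=\int Z^2/\int Z$ therefore satisfies $B\leq Cq^\nu B^{1/q}$. Since $q\geq2$ and $q^{1/(q-1)}\leq e$, we conclude that $B\leq C'q^\nu$.
\end{proof}

The next step is the usual level set argument for $H^1$--$\BMO$ duality, cf.\ \cite{CF}.

\begin{lemma}\label{lem:dual}
Let $(\omega_j)$ and $(a_j)$ be adapted, and suppose that $(\omega_j)$ satisfies \eqref{eq:box}. Then
$$\sum_j\int\sqrt{a_j\omega_j}\leq C(\log(L+8))^{\nu/2}\int\Big(\sum_ja_j\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $B=C(\log(L+8))^\nu$ be the constant of Lemma~\ref{lem:box}, and let $A=(\sum_ja_j)^{1/2}$. For $t\in\Z$ put
$$U_t=\{A>2^t\},\qquad G_{j,t}=\{\E_j\chi_{U_t}\geq1/2>\E_j\chi_{U_{t+1}}\}.$$
For each $j$, the sets $G_{j,t}$ cover $\{a_j>0\}$. The family $(\omega_j\chi_{G_{j,t}})_j$ is adapted and satisfies \eqref{eq:box}. Its sum $Z_t$ obeys
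$$\int Z_t\leq2\int_{U_t}Z_t\leq2\Big(B|U_t|\int Z_t\Big)^{1/2},$$
so $\int Z_t\leq4B|U_t|$. By Doob's $L^2$ inequality in each variable, the set $\widetilde U_t=\bigcup_jG_{j,t}$ has measure at most $C|U_t|$. Hence
$$\sum_j\int_{G_{j,t}}a_j\leq2\int_{\widetilde U_t\setminus U_{t+1}}A^2\leq C4^t|U_t|.$$
The Cauchy--Schwarz inequality now gives $\sum_j\int\sqrt{a_j\omega_j}\leq C\sqrt B\sum_t2^t|U_t|\leq C\sqrt B\int A$.
\end{proof}

\subsection{Polynomial symbols}
We need the classical estimate for the Lusin area function \cite[Ch.~XIV]{Zyg}. If $\Delta(\zeta)\subset\D$ is the Stolz region of a fixed aperture at $\zeta\in\T$, and $dA$ is area measure, then
\begin{equation}\label{eq:lusin}
\int_\T\Big(\int_{\Delta(\zeta)}|G'|^2\,dA\Big)^{1/2}\leq C\|G\|_1,\quad G\in H^1(\T).
\end{equation}

\begin{theorem}\label{thm:polydisc}
For $N\geq16$, the supremum of $\|P\|_*/\|\Ha_P\|$ over analytic polynomials $P\neq0$ on $\T^d$ of degree at most $N$ in each variable lies between $c\LL_d(N)$ and $C\LL_d(N)$.
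\end{theorem}

\begin{proof}
The lower bound follows from \eqref{eq:test} and Corollary~\ref{cor:tensor}. For the upper bound, let $L$ be the least integer with $2^L\geq N$, and let $r=1-2^{-L}$. Fix an analytic polynomial $F$. Put $F_r(z)=F(rz)$ and $\widetilde P(z)=P(z/r)$. The matrix $\Ha_{\widetilde P}$ is obtained by multiplying $\Ha_P$ on both sides by a diagonal matrix of norm at most $r^{-dN}\leq4^d$. Hence $\|\Ha_{\widetilde P}\|\leq16^d\|\Ha_P\|$.

Define $Dz^n=\prod_i(n_i+1)z^n$. On $\D$, let $d\lambda=\pi^{-1}\log|z|^{-2}\,dA$. Since $\int|z|^{2n}\,d\lambda=(n+1)^{-2}$,
\begin{equation}\label{eq:pairing}
\scal{F,P}=\scal{F_r,\widetilde P}=\int_{\D^d}DF_r\,\overline{D\widetilde P}\,d\lambda^d.
\end{equation}
For a dyadic arc $I$, let $Q_I=\{z\in\D:z/|z|\in I,\ 1-|z|\leq|I|\}$, with $Q_\T=\D$. If $|I|>2^{-L}$, let $T_I$ be $Q_I$ with the boxes of the two halves of $I$ removed. If $|I|=2^{-L}$, let $T_I=Q_I$. For a dyadic rectangle $R$, let $Q_R$ and $T_R$ be the corresponding products. On each rectangle $R$ with side lengths $2^{-j_i}$, set
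$$\omega_j=\frac1{|R|}\int_{T_R}|D\widetilde P|^2\,d\lambda^d,\qquad a_j=\frac1{|R|}\int_{T_R}|DF_r|^2\,d\lambda^d.$$
These families are adapted. The sets $T_R$ partition $\D^d$, so \eqref{eq:pairing} gives $|\scal{F,P}|\leq\sum_j\int\sqrt{a_j\omega_j}$. By Lemma~\ref{lem:dual}, it suffices to prove that
\begin{equation}\label{eq:two}
\E_j\sum_{k\geq j}\omega_k\leq C\|\Ha_{\widetilde P}\|^2\quad\text{and}\quad\int\Big(\sum_ja_j\Big)^{1/2}\leq C\|F\|_1.
\end{equation}

For the first estimate, let $g(z,a)=\log|(1-\bar az)/(z-a)|^2$, and let $k_a=(\sqrt{1-|a|^2}\,a^n)_{n\in\N}$, a unit vector. Let $p$ be a polynomial of one variable and $B(z)=zp(z)$. Then $B'=Dp$ and
$$\frac{B(z)-B(a)}{z-a}=\sum_{m,n\in\N}\hat p(m+n)z^ma^n.$$
The Littlewood--Paley identity therefore reads
$$\frac1\pi\int_\D|Dp(z)|^2g(z,a)\,dA(z)=\int_\T|B(\zeta)-B(a)|^2\frac{1-|a|^2}{|\zeta-a|^2}=\|\Ha_pk_a\|^2.$$
This is an identity between quadratic forms in $p$. Polarizing and taking tensor products, we obtain for all $a\in\D^d$ that
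$$\frac1{\pi^d}\int_{\D^d}|D\widetilde P|^2\prod_ig(z_i,a_i)\,dA^d=\|\Ha_{\widetilde P}(k_{a_1}\otimes\cdots\otimes k_{a_d})\|^2\leq\|\Ha_{\widetilde P}\|^2.$$
Let $a_I=(1-|I|)\zeta_I$, where $\zeta_I$ is the center of $I$. Then $\log|z|^{-2}\leq C|I|g(z,a_I)$ on $Q_I$. This is trivial for $I=\T$, and otherwise it follows from $g(z,a)\geq(1-|a|^2)(1-|z|^2)/|1-\bar az|^2$. Hence
$$\frac1{|R|}\int_{Q_R}|D\widetilde P|^2\,d\lambda^d\leq C\|\Ha_{\widetilde P}\|^2,$$
which is the first estimate in \eqref{eq:two}.

For the second estimate, suppose first that $d=1$, and consider the arcs $I\ni\zeta$ with $2^{-L}\leq|I|\leq1/2$. For $z\in T_I$ we have $\log|z|^{-2}\leq C|I|$ and $1-|rz|\geq|I|/2$. Thus the disjoint sets $rT_I$ lie in a Stolz region $\Delta(\zeta)$ of fixed aperture. Also, $DF_r(z)=(DF)(rz)$, where $DF=(zF)'$. The term $a_0$ only involves $|z|<1/2$, so $a_0\leq C\|F\|_1^2$ by Cauchy's estimates. Consequently,
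$$\sum_ja_j(\zeta)\leq C\|F\|_1^2+C\int_{\Delta(\zeta)}|(zF)'|^2\,dA,$$
and \eqref{eq:lusin} gives the estimate.

We may write $(\sum_ja_j(\zeta))^{1/2}=\|J_\zeta F\|$, where $J_\zeta$ is a linear map into a Hilbert space. By averaging over random signs and using the Kahane--Khintchine inequality, the estimate $\int\|J_\zeta F\|\leq C\|F\|_1$ extends to polynomials with values in a Hilbert space. For general $d$ we have $(\sum_ja_j(\zeta))^{1/2}=\|(J_{\zeta_1}\otimes\cdots\otimes J_{\zeta_d})F\|$. Applying the vector-valued estimate in one variable at a time completes the proof.
\end{proof}

\subsection{Finite sections}
For $a=(a_n)_{n\in\{0,\ldots,2N\}^d}$, let $\Ha^N_a=\{a_{j+k}\}_{j,k\in\{0,\ldots,N\}^d}$. We pass to these matrices by a three-term splitting of the kind used in one variable, cf.\ \cite{NF,Roc}.

\begin{proposition}\label{prop:finite}
For $N\geq16$ there is $b\in L^\infty(\T^d)$ with $\hat b(n)=a_n$ for $n\in\{0,\ldots,2N\}^d$ and $\|b\|_\infty\leq C\LL_d(N)\|\Ha^N_a\|$.
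\end{proposition}

\begin{proof}
Suppose first that $d=1$, but allow the $a_n$ to be operators. Let
$$\tau(n)=1-\frac{|n-N|}{N+1},\qquad\sigma(n)=\frac{(N-n)_+}{N+1},$$
so that $\tau(n)+\sigma(n)+\sigma(2N-n)=1$ for $0\leq n\leq2N$. We claim that each of the sequences
$$\tau(n)a_n,\qquad\sigma(n)a_n,\qquad\sigma(n)a_{2N-n},$$
extended by zero, generates an infinite Hankel matrix of norm at most $\|\Ha^N_a\|$.

The first sequence has the symbol $\sum_n\tau(n)a_nz^n=(N+1)^{-1}\sum_{j,k=0}^Na_{j+k}z^jz^k$, whose norm on $\T$ is at most $\|\Ha^N_a\|$. For the second, note that $\sigma(n)=\int z^n\,d\mu$ for $n\geq0$, where $\mu$ is a multiple of a Fej\'er kernel and has mass less than $1$. The matrix $\{\sigma(j+k)a_{j+k}\}$ vanishes unless $j,k\leq N$, and it is the $\mu$-integral of the matrices $\{z^ja_{j+k}z^k\}_{j,k\leq N}$. The third case follows from the second by reversing the rows and columns of $\Ha^N_a$.

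For general $d$, apply the claim in each variable in turn. This writes $a$ as a sum of $3^d$ sequences. After reflections $n_i\mapsto2N-n_i$ in some of the variables, each is the coefficient sequence of a polynomial $P$ of degree at most $2N$ in each variable, with $\|\Ha_P\|\leq\|\Ha^N_a\|$. Take bounded symbols from Theorem~\ref{thm:polydisc}, undo the reflections, which does not change supremum norms, and add.
\end{proof}

\section{On convex sets and polytopes}\label{sec:convex}

The first three lemmas will be used to place counterexamples in a convex set.

\begin{lemma}\label{lem:corner}
Suppose that the open convex set $\Xi$ has two distinct supporting hyperplanes at $0\in\partial\Xi$. Then, in suitable linear coordinates, $\Xi\subset\R_+^2\times\R^{d-2}$, and every finite subset of $\R_+^2\times\{0\}$ lies in $t\Xi$ for all large $t$.
\end{lemma}

\begin{proof}
The sets $t\Xi$ increase with $t$ to an open convex cone $\cone$, on which two independent linear functionals are positive. Choose a two-dimensional subspace $\Pi$ that meets $\cone$ and on which these functionals remain independent. Then $\cone\cap\Pi=\R_+e_1+\R_+e_2$ for some basis $e_1,e_2$ of $\Pi$. The line $\R e_2$ does not meet $\cone$. By the Hahn--Banach theorem there is a linear functional $x_1$ that is positive on $\cone$ and vanishes at $e_2$. Necessarily $x_1(e_1)>0$. Choose $x_2$ symmetrically, and complete the coordinate system with functionals vanishing on $\Pi$.
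\end{proof}

\begin{lemma}\label{lem:caps}
Let $\Xi=\Xi'\times\R^{d-k}$, where $k\geq2$ and $\Xi'\subset\R^k$ is open, convex, and contains no line. Suppose that $\Xi$ has only one supporting hyperplane at each boundary point. Then for every $J$ there are $\varepsilon>0$ and linear functionals $\lambda_1,\ldots,\lambda_J$, with $m_j=\inf_\Xi\lambda_j>-\infty$, such that the caps $U_j=\{x\in\Xi:\lambda_j(x)<m_j+\varepsilon\}$ are pairwise disjoint.
\end{lemma}

\begin{proof}
We may assume that $k=d$. The recession cone of $\overline\Xi$ is closed and contains no line. Hence the functionals that are positive on its non-zero elements form a non-empty open set, and they have compact sublevel sets in $\overline\Xi$. Since $k\geq2$, we can choose $J$ of them that are pairwise linearly independent. No two attain their minima at the same point, for that point would have two supporting hyperplanes. By compactness, the caps are disjoint for small $\varepsilon$.
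\end{proof}

\begin{lemma}\label{lem:flag}
Let $\Xi$ be an open convex polytope. There are $\eta\in(0,1)$ and affine coordinates in which
$$\{x:0<x_1<\eta,\ 0<x_{k+1}<\eta x_k\text{ for }1\leq k<d\}\subset\Xi\subset\R_+^d.$$
\end{lemma}

\begin{proof}
Choose faces $F_0\subset F_1\subset\cdots\subset F_d=\overline\Xi$ with $\dim F_k=k$, and translate so that $F_0=\{0\}$. Let $v_k$ be a point in the relative interior of $F_k$. Let $x_k$ be a linear functional that is non-negative on $\overline\Xi$, vanishes there exactly on $F_{k-1}$, and satisfies $x_k(v_k)=1$. The matrix $\{x_k(v_i)\}$ is unitriangular. So the $x_k$ are coordinates, and $x=\sum_kt_kv_k$ with $t_k=x_k+\sum_{i>k}c_{ki}x_i$ for some constants $c_{ki}$. For small $\eta$, the points of the set on the left satisfy $t_k>0$ and $\sum_kt_k<1$, and hence lie in $\Xi$.
\end{proof}

For the upper bound we need to localize to parallelepipeds. Smooth partitions of unity suffice for simple polytopes, as in \cite{CP}, but a non-simple vertex requires singular ones. Call a smooth function $\mu$ on an open set $U$ a \emph{multiplier of $U$} if
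$$\|\widehat{\mu\varphi}\|_1\leq C\|\hat\varphi\|_1,\quad\varphi\in C_c^\infty(U).$$
Functions in $C_c^\infty(\R^d)$ are multipliers, and so are products and restrictions of multipliers. By Fubini's theorem, a multiplier of $U'\subset\R^{d-1}$ is also a multiplier of $\R\times U'$.

\begin{lemma}\label{lem:hom}
Let $\cone$ be an open convex cone whose closure contains no line. Every smooth function on $\R^d\setminus\{0\}$ that is homogeneous of degree $0$ is a multiplier of $\cone$.
\end{lemma}

\begin{proof}
Such functions are bounded Fourier multipliers on the real Hardy space $H^1(\R^d)$. This space is normed by $\|\sup_{t>0}|F*\Phi_t|\|_1$, where $\Phi$ is any Schwartz function with $\int\Phi\neq0$ and $\Phi_t=t^{-d}\Phi(\cdot/t)$; see \cite[Ch.~III]{Ste}. Choose $e$ with $e\cdot\xi\geq|\xi|$ on $\cone$, and $\Phi$ with $\hat\Phi(\xi)=\exp(-2\pi e\cdot\xi)$ on $\cone$. If $\hat F\in C_c^\infty(\cone)$, then $F*\Phi_t(x)=F(x+ite)$. On each line parallel to $e$, the function $F$ belongs to the analytic Hardy space $H^1$ of the upper half-plane. The Hardy--Littlewood maximal theorem on these lines gives $\|F\|_{H^1(\R^d)}\leq C\|F\|_1$, and the lemma follows.
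\end{proof}

Write $d_U(\xi)=\dist(\xi,\R^d\setminus U)$. A \emph{decomposition} of $U$ consists of finitely many open sets $U_i\subset U$ and multipliers $\mu_i$ of $U$ such that $\sum_i\mu_i=1$ on $U$ and, for some $c>0$,
\begin{equation}\label{eq:decomp}
d_{U_i}(\xi)\geq c\,d_U(\xi)\quad\text{whenever }\mu_i(\xi)\neq0.
\end{equation}

\begin{lemma}\label{lem:decomp}
Every open convex polytope $\Omega$ has a decomposition into parallelepipeds.
\end{lemma}

\begin{proof}
By a corner we mean a set of the form $\R_+^k\times\R^{d-k}$, $0\leq k\leq d$, in some linear coordinates. We first show by induction on $d$ that every open convex polyhedral cone $\cone\subset\R^d$ has a decomposition into corners. This is trivial for $d=1$. If $\overline\cone$ contains a line, then $\cone=\R\times\cone'$, and we use a decomposition of $\cone'$.

Suppose that $\overline\cone$ contains no line. For a unit vector $v\in\overline\cone$, let $\cone^v\supset\cone$ be the intersection of those half-spaces defining $\cone$ whose boundaries contain $v$. It coincides with $\cone$ near $v$. In coordinates where $v=(1,0)$ it has the form $\R\times\cone'$, so it has a decomposition into corners $\R\times\cone_i'$, with multipliers $\mu_i^v$. Choose a small open simplex $\Delta_i\subset\cone_i'$ that coincides with $\cone_i'$ near $0\in\R^{d-1}$. Then
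$$\cone_i^v=\{t(1,\xi'):t>0,\ \xi'\in\Delta_i\}$$
is a corner contained in $\cone$, and it coincides with $\R\times\cone_i'$ near $v$. Thus, for some $r>0$ and all $\xi\in\cone$ near $v$ with $\mu_i^v(\xi)\neq0$,
$$d_{\cone_i^v}(\xi)\geq\min\big(d_{\R\times\cone_i'}(\xi),r\big)\geq\min\big(c\,d_{\cone^v}(\xi),r\big)\geq c'd_\cone(\xi).$$
The multipliers $\mu_i^v$ produced by this induction are homogeneous of degree $0$, so the resulting inequality extends to a conical neighborhood of $v$. Finitely many such neighborhoods cover $\overline\cone\setminus\{0\}$. Let $(\chi_v)$ be a subordinate smooth partition of unity, homogeneous of degree $0$. By Lemma~\ref{lem:hom}, the corners $\cone_i^v$ and the functions $\chi_v\mu_i^v$ form a decomposition of $\cone$.

Now let $x\in\overline\Omega$. There is a polyhedral cone $\cone$ such that $x+\cone$ contains $\Omega$ and coincides with it near $x$. Decompose $\cone$ into corners $\cone_i$. Each $x+\cone_i$ coincides near $x$ with a small parallelepiped contained in $\Omega$. As above, \eqref{eq:decomp} holds near $x$ for these parallelepipeds and the translated multipliers. Cover $\overline\Omega$ by finitely many such neighborhoods, and multiply by a subordinate partition of unity in $C_c^\infty(\R^d)$.
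\end{proof}

\section{General domain Hankel operators}\label{sec:hankel}

We begin by transferring polynomials from the polydisc. Below, $\phi$ denotes a function in $C_c^\infty(\R^d)$, supported in a sufficiently small ball around $0$, with $\phi(0)=1$ and $\hat\phi\geq0$.

\begin{lemma}\label{lem:transfer}
Let $\Xi\subset\R_+^k\times\R^{d-k}$ be open and convex, and let $P\neq0$ be an analytic polynomial on $\T^k$. Suppose that the open set $U\subset\Omega$ contains $(n,0)$ for every $n$ in the spectrum of $P$. Then $f=\sum_n\hat P(n)\delta_{(n,0)}$ satisfies
$$\|\Gamma_f\|\leq\|\Ha_P\|,\qquad\|f\|_{*,U}\geq\|P\|_2^2/\|P\|_1.$$
\end{lemma}

\begin{proof}
Extend $g\in C_c^\infty(\Xi)$ by zero, and let $\mathbf1=(1,\ldots,1)$. For $j\in\N^k$, $s\in(0,1)^k$, and $y\in\R^{d-k}$ with $(j+s,y)\in\Xi$, we have
$$\Gamma_f(g)(j+s,y)=\sum_{i\in\N^k}\hat P(i+j+\mathbf1)\,g(i+\mathbf1-s,-y).$$
The matrix appearing here is a submatrix of $\Ha_P$. Summing squares over $j$ and integrating over $s$ and $y$ proves the first inequality.

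For the second, let $\varphi=\sum_n\overline{\hat P(n)}\phi(\cdot-(n,0))$. Then $\varphi\in C_c^\infty(U)$ and $(f,\varphi)=\|P\|_2^2$. Moreover $|\hat\varphi|=\hat\phi\,|P\circ\pi|$, where $\pi(x)=(e^{2\pi ix_1},\ldots,e^{2\pi ix_k})$. The image of the measure $\hat\phi(x)\,dx$ under $\pi$ has Fourier coefficients $\phi(-n,0)$, which vanish for $n\neq0$. It is therefore normalized Lebesgue measure on $\T^k$, and $\|\hat\varphi\|_1=\|P\|_1$.
\end{proof}

\begin{theorem}\label{thm:convex}
Nehari's theorem holds for an open convex set $\Xi\subset\R^d$ if and only if $\Xi$ is $\R^d$, a half-space, or a slab between two parallel hyperplanes.
\end{theorem}

\begin{proof}
In suitable coordinates $\Xi=\Xi'\times\R^{d-k}$, where $\Xi'\subset\R^k$ contains no line. The sets in the statement are those with $k\leq1$.

Suppose that $k\leq1$, so that $\Xi=I\times\R^{d-1}$ for an interval $I$, and let $\Gamma_f$ be bounded. Take $f_n$ as in \eqref{eq:approx}, with $\Xi_n=I_n\times\R^{d-1}$. For $\varphi\in C_c^\infty(\Omega)$ and $t\in\R^{d-1}$, put
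$$f_n^t(s)=\int f_n(s,y)e^{2\pi it\cdot y}\,dy,\qquad\varphi^t(s)=\int\varphi(s,y)e^{-2\pi it\cdot y}\,dy.$$
Partial Fourier transforms turn $\Gamma_{f_n,\Xi_n}$ into the direct integral of the operators $\Gamma_{f_n^t,I_n}$. Hence $\|\Gamma_{f_n^t,I_n}\|\leq\|\Gamma_f\|$ for almost every $t$. When $n$ is so large that $\supp\varphi\subset2\Xi_n$, the one-variable theorem gives
$$|(f_n,\varphi)|\leq\int|(f_n^t,\varphi^t)|\,dt\leq C\|\Gamma_f\|\int\|\hat\varphi(\cdot,t)\|_{L^1(\R)}\,dt=C\|\Gamma_f\|\|\hat\varphi\|_1.$$
Letting $n\to\infty$, we see that $\Gamma_f$ has a bounded symbol.

Now let $k\geq2$. We show that \eqref{eq:nehari} fails. Suppose first that some boundary point, which we take to be $0$, has two supporting hyperplanes. Use the coordinates of Lemma~\ref{lem:corner}, and let $P$ be the polynomial of Theorem~\ref{thm:example}. For large $t$, Lemma~\ref{lem:transfer} applies to $t\Xi$ with $U=t\Omega$. After rescaling, we obtain $f$ with $\|\Gamma_{f,\Xi}\|\leq18$ and $\|f\|_{*,\Omega}\geq\sqrt M/8$. Here $M$ is arbitrary.

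Otherwise Lemma~\ref{lem:caps} applies, and we argue as in \cite{Bam1,BrP}. Choose $\xi_j\in\Omega$ with $\lambda_j(\xi_j)<2m_j+\varepsilon$, and let $f=\sum_{j=1}^J\delta_{\xi_j}$. If $x,y\in\Xi$ and $x+y=\xi_j$, then $x,y\in U_j$. Thus the points $\xi_j$ are distinct, and $\Gamma_f$ is an orthogonal sum of contractions on the spaces $L^2(U_j)$. Hence $\|\Gamma_f\|\leq1$. For $\varphi=\sum_j\phi(\cdot-\xi_j)$ we have $(f,\varphi)=J$ and
$$\|\hat\varphi\|_1\leq\Big(\int\Big|\sum_je^{-2\pi i\xi_j\cdot x}\Big|^2\hat\phi(x)\,dx\Big)^{1/2}=\sqrt J.$$
So $\|f\|_{*,\Omega}\geq\sqrt J$, where $J$ is arbitrary.
\end{proof}

We turn to polytopes, starting with the cube.

\begin{proposition}\label{prop:cube}
Let $N\geq16$ and $\Xi=(-1,N+1)^d$. If $\varphi$ is smooth and supported in $[2,2N-2]^d$, then
$$|(f,\varphi)|\leq C\LL_d(N)\|\Gamma_{f,\Xi}\|\|\hat\varphi\|_1,$$
where $C$ depends only on $d$.
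\end{proposition}

\begin{proof}
Fix $\chi\in C_c^\infty((-1,1)^d)$ whose integer translates sum to $1$. Then $\int\chi=1$, so the integer translates of $\Lambda=\chi*\chi$ also sum to $1$. Fix $\kappa\in C_c^\infty((-2,2)^d)$ with $\kappa=1$ on $\supp\Lambda$. Let $e_t(\xi)=e^{2\pi it\cdot\xi}$, and let $c_n$ be the Fourier transform of $\kappa(\cdot-n)\varphi$, $n\in\Z^d$. It vanishes unless $n\in\{0,\ldots,2N\}^d$. For such $n$, put $a_n(t)=(f,e_t\Lambda(\cdot-n))$. Since $\varphi=\sum_n\Lambda(\cdot-n)\kappa(\cdot-n)\varphi$, Fourier inversion gives
\begin{equation}\label{eq:discretize}
(f,\varphi)=\int_{\R^d}\sum_na_n(t)c_n(t)\,dt.
\end{equation}

For $j\in\{0,\ldots,N\}^d$, the functions $g_j=e_t\chi(\cdot-j)$ are supported in $\Xi$ and have bounded overlap. Moreover,
$$a_{j+k}(t)=(f,g_j*g_k)=\int_\Xi\Gamma_f(g_j)\,g_k.$$
Hence $\|\Ha^N_{a(t)}\|\leq C\|\Gamma_f\|$ for every $t$. On the other hand,
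$$c_n(t)=\int_{\R^d}\hat\varphi(t-s)\hat\kappa(s)e^{-2\pi in\cdot s}\,ds,$$
so the $c_n(t)$ are the Fourier coefficients of the periodization of $s\mapsto\hat\varphi(t-s)\hat\kappa(s)$. By Proposition~\ref{prop:finite},
$$\Big|\sum_na_n(t)c_n(t)\Big|\leq C\LL_d(N)\|\Gamma_f\|\int_{\R^d}|\hat\varphi(t-s)\hat\kappa(s)|\,ds.$$
Insert this in \eqref{eq:discretize} and integrate over $t$.
\end{proof}

\begin{theorem}\label{thm:polytope}
Let $\Xi\subset\R^d$ be an open convex polytope. There are constants $c,C,\delta_0>0$, depending on $\Xi$, such that
$$c\LL_d(1/\delta)\leq\sup\{\|f\|_{*,\Omega_\delta}:\|\Gamma_f\|=1\}\leq C\LL_d(1/\delta),\quad0<\delta<\delta_0.$$
\end{theorem}

\begin{proof}
Decompose $\Omega$ into parallelepipeds $Q_i$ with multipliers $\mu_i$, by Lemma~\ref{lem:decomp}. Let $\varphi\in C_c^\infty(\Omega_\delta)$. By \eqref{eq:decomp}, $\mu_i\varphi$ is supported in $\{d_{Q_i}\geq c\delta\}$. For an integer $N$ comparable to $1/\delta$, an affine map of $Q_i$ onto $(-2,2N+2)^d$ takes this set into $[2,2N-2]^d$. Since $\frac12Q_i\subset\Xi$, we have $\|\Gamma_{f,\frac12Q_i}\|\leq\|\Gamma_{f,\Xi}\|$. Proposition~\ref{prop:cube} therefore gives
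$$|(f,\varphi)|\leq\sum_i|(f,\mu_i\varphi)|\leq C\LL_d(N)\|\Gamma_f\|\sum_i\|\widehat{\mu_i\varphi}\|_1\leq C\LL_d(1/\delta)\|\Gamma_f\|\|\hat\varphi\|_1.$$

For the lower bound, use the coordinates of Lemma~\ref{lem:flag}, which change distances by a bounded factor. Let $N\geq16$ and $\tau=\eta/(5N)$. The box $\prod_{k=1}^d[\tau^k/2,(N+1)\tau^k]$ lies in $\Xi$, and $\Xi\subset\Omega$ because $0\in\overline\Xi$. Hence the points
$$(\tau n_1,\tau^2n_2,\ldots,\tau^dn_d),\quad n\in\{1,\ldots,N\}^d,$$
lie in $\Omega_\delta$ provided that $\delta\leq cN^{-d}$. Let $N$ be the largest integer satisfying this inequality. For small $\delta$ we have $N\geq16$, and $\LL_d(N)$ is comparable to $\LL_d(1/\delta)$. Rescale the $k$th coordinate by $\tau^{-k}$, and apply Lemma~\ref{lem:transfer} to the polynomial of Corollary~\ref{cor:tensor}.
\end{proof}

\section{Extension of multilevel block Toeplitz matrices}\label{sec:toeplitz}

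For $a=(a_n)_{n\in\{-N,\ldots,N\}^d}$, let $T_a=\{a_{j-k}\}_{j,k\in\{0,\ldots,N\}^d}$. Recall that an infinite matrix $\{\tilde a_{j-k}\}_{j,k\in\N^d}$ is bounded on $\ell^2(\N^d)$ precisely when $\tilde a=\hat b$ for some $b\in L^\infty(\T^d)$, and that its norm is then $\|b\|_\infty$.

\begin{theorem}\label{thm:toeplitz}
There are constants $c,C>0$, depending only on $d$, such that $c\LL_d(N)\leq C_d(N)\leq C\LL_d(N)$ for $N\geq16$.
\end{theorem}

\begin{proof}
Replacing the column index $k$ by $N\mathbf1-k$ turns $T_a$ into $\Ha^N_{a'}$, where $a'_n=a_{n-N\mathbf1}$. So $C_d(N)$ is the least constant for which every $a'$ can be interpolated on $\{0,\ldots,2N\}^d$ by the Fourier coefficients of a function $b$ with $\|b\|_\infty\leq C_d(N)\|\Ha^N_{a'}\|$. The upper bound is thus Proposition~\ref{prop:finite}.

For the lower bound, let $a'=\hat P$, where $P$ is the polynomial of Corollary~\ref{cor:tensor}. Then $\|\Ha^N_{a'}\|=\|\Ha_P\|$. Every interpolating function $b$ satisfies $\|P\|_2^2=\scal{b,P}\leq\|b\|_\infty\|P\|_1$, and hence $\|b\|_\infty\geq c\LL_d(N)\|\Ha^N_{a'}\|$.
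\end{proof}

\end{document}
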